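\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\rr}{\overline{\mathsf{r}}}
\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\Tor}{\mathsf{Tor}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\inv}{^{-1}}
\let\phi\varphi

\begin{document}

\title{Extremal intersections and prime extensions\\ in free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if two non-cyclic subgroups of a free group achieve
equality in the strengthened Hanna Neumann inequality, then the
malnormal closure of one of them has rank two and contains a conjugate
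of the other. For malnormal subgroups this determines all the cases of
equality. The same method gives free group versions of the theorems of
Ritt and Fried on decompositions of polynomials. An endomorphism of a
free group is prime exactly when its Fox Jacobian is irreducible, and
any two prime decompositions of an injective endomorphism with
compressed image are related by moves of four kinds. In rank two we
obtain a presentation of the monoid of injective endomorphisms, and we
answer a question of Thom.
\end{abstract}

\section{Introduction}

A subgroup of a free group $F$ is determined up to isomorphism by its
rank, but the way ranks vary over the lattice of subgroups is
intricate. Stallings graphs \cite{St} make this lattice accessible to
computation. Miasnikov, Ventura and Weil \cite{MVW} organized it
around an analogy with fields, calling $H\le K$ an \emph{algebraic
extension} if no proper free factor of $K$ contains $H$. A finitely
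generated subgroup has finitely many algebraic extensions. One of them
is its \emph{malnormal closure}, the least malnormal subgroup
containing it.

The best known statement about ranks concerns intersections. For
finitely generated $H,K\le F$, put $\rr(H)=\max(\rk(H)-1,0)$ and let
$\rr(H,K)$ be the sum of the numbers $\rr(H\cap gKg\inv)$ over the
double cosets $HgK$. The strengthened Hanna Neumann inequality
\begin{equation}\label{HN}
\rr(H,K)\le\rr(H)\,\rr(K)
\end{equation}
was conjectured in this form by W.~Neumann \cite{WN} and proved by
Friedman \cite{F} and Mineyev \cite{Mi}. This paper deals with two
related questions. When does equality hold in \eqref{HN}? And what is
the structure of the algebraic extensions along which the rank stays
constant? The closest earlier results are the following.
\begin{itemize}
\item Kent \cite{Ke} and Louder and McReynolds \cite{LM} showed in
2009 that two subgroups of rank two with an intersection of rank two
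have a join of rank two. Ivanov asked whether
$\rr(H\cap K)=\rr(H)\rr(K)>0$ always forces the join to have rank two.
Soroko \cite{So}, who records the question, settled the case
$\rk(H)=2$.
\item Jaikin-Zapirain \cite{J} characterized compressed subgroups
homologically in 2024. He deduced that the extensions of least rank of
a given subgroup are closed under intersections and joins.
\item Thom \cite{Th} studied the resulting lattice in rank two in
2026, as an analogue of the factorization of an integer. He showed
that it need not be modular, and asked whether it has at most four
elements when its height is two.
\end{itemize}

Our first main result is Theorem~\ref{main}: \emph{if $H$ and $K$ are
non-cyclic and equality holds in \eqref{HN}, then the malnormal
closure of one of them has rank two and contains a conjugate of the
other}. Thus \eqref{HN} is strict for non-cyclic malnormal subgroups,
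unless one of them has rank two and contains a conjugate of the other.
For general subgroups the theorem is a necessary condition, and we do
not list all the extremal pairs. A positive answer to Ivanov's
question follows from it.

For the second question, the model is the theory of the field
extensions $\mathbb C(f)\subseteq\mathbb C(x)$, with $f$ a polynomial.
Ritt \cite{R} proved that any two decompositions of $f$ into
indecomposable polynomials are related by a few explicit moves. Fried
\cite{Fr} proved that $(f(x)-f(y))/(x-y)$ is irreducible when $f$ is
indecomposable, with the exception of powers and Chebyshev
polynomials. We establish both statements for free groups. \emph{An
endomorphism is prime if and only if its Fox Jacobian is an
irreducible matrix over $\Q F$} (Corollary~\ref{jacobian}). This
complements Birman's theorem \cite{Bi} that invertible Jacobians
characterize automorphisms. Moreover, \emph{any two maximal chains of
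extensions of the same rank, from a compressed subgroup to $F$, are
related by moves of four kinds} (Theorem~\ref{ritt}). In rank two the
moves are explicit identities (Theorem~\ref{rank two}), and Thom's
question has a positive answer (Corollary~\ref{height}).

All these results rest on one observation. When a module has Euler
characteristic zero and no cycles, each of its vectors is the boundary
of a unique infinite chain with well-ordered support on the Cayley
tree. Uniqueness confines this chain to the overlaps of certain
subtrees, and malnormality makes the overlaps finite. The setting is
borrowed from the proofs of \eqref{HN}. Essential edges are due to
Mineyev \cite{Mi}, and their treatment by Malcev--Neumann series to
Dicks \cite{Di}. Kernels of generic linear forms come from Friedman
\cite{F}, and twisted coefficients are used by Antol\'\i n and
Jaikin-Zapirain \cite{AJ}. The idea of proving that a submodule comes
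from a subgroup is central in \cite{J}.

Section~\ref{sec prelim} collects what we need on graphs and modules.
Section~\ref{sec HN} treats the equality case of \eqref{HN}.
Section~\ref{sec prime} characterizes prime extensions, and
Section~\ref{sec ritt} compares decompositions into prime extensions.
Section~\ref{sec open} lists some questions that remain open.

\section{Preliminaries}\label{sec prelim}

Throughout, $F$ is a free group with a finite basis $A$, and $T$ is
its Cayley tree, with an edge $(g,a)$ from $g$ to $ga$ for each
$g\in F$ and $a\in A$. A \emph{cell} is a vertex or an edge. We fix a
total order on $F$ that is invariant on both sides, and a total order
on $A$. The edges of $T$ are ordered lexicographically.

A subgroup $H\le K$ is \emph{malnormal} in $K$ if $H\cap gHg\inv=1$
for all $g\in K\setminus H$. Equivalently, no non-trivial element of
$K$ fixes two points of $K/H$. A finitely generated $H$ is
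\emph{compressed} in $K$ if no intermediate subgroup has smaller rank.

\subsection{Graphs and immersions}

Let $H\ne1$ be finitely generated. For $x\in F/H$, let $T_x$ be the
minimal subtree of $T$ invariant under the stabilizer of $x$. The
pairs $(x,c)$, with $c$ a cell of $T_x$, form a forest. Its quotient
by $F$ is the Stallings graph of $H$ with its tail removed, which we
write $\Gamma(H)$. We have $\chi(\Gamma(H))=-\rr(H)$, and an inclusion
$H\le K$ induces an immersion $\Gamma(H)\to\Gamma(K)$.

Similarly, the \emph{pullback} $\Gamma(H,K)$ is the quotient by $F$ of
the set of triples $(x,y,c)$ with $x\in F/H$, $y\in F/K$ and $c$ a
cell of $T_x\cap T_y$. It is a finite graph, immersed in $\Gamma(H)$
and in $\Gamma(K)$. Its components other than trees carry the
non-trivial groups $H\cap gKg\inv$, one for each double coset
\cite{St,WN}. In particular, if $K$ is malnormal, then
$T_y\cap T_{y'}$ is finite for distinct $y,y'\in F/K$.

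Call a finite graph \emph{branched} if all its valences are at least
$2$ and none of its components is a circle. The empty graph is
allowed. Since $\chi$ is the sum of $1-\mathrm{val}(v)/2$ over the
vertices, a proper branched subgraph of a branched graph has strictly
larger Euler characteristic. The largest branched subgraph of
$\Gamma(H,K)$ has Euler characteristic $-\rr(H,K)$.

Let $f\colon\Gamma\to\Delta$ be an immersion of finite graphs. We call
$f$ \emph{malnormal} if no non-trivial reduced closed path in $\Delta$
has two distinct closed lifts. This holds for
$\Gamma(H,K)\to\Gamma(K)$ if $H$ is malnormal in $F$, and for
$\Gamma(H)\to\Gamma(K)$ if $H$ is malnormal in $K$.

Fix an integer $m\ge1$. For a subgraph $\Lambda$ of $\Gamma$ and a
cell $c$ of $\Delta$, let $\mu_\Lambda(c)$ be the number of preimages
of $c$ in $\Lambda$. With $s^+=\max(s,0)$, put
$$\delta(\Lambda)=\sum_{v\text{ vertex}}(\mu_\Lambda(v)-m)^+
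-\sum_{e\text{ edge}}(\mu_\Lambda(e)-m)^+ .$$

\begin{lem}\label{count}
Let $\Delta'$ be a subgraph of $\Delta$ containing $f(\Lambda)$, with
all valences at least $2$. Then
$\delta(\Lambda)\le\chi(\Lambda)-m\chi(\Delta')$. If equality holds,
then $(m-\mu_\Lambda)^+$ is constant on each component of $\Delta'$,
and zero on the components that are not circles.
\end{lem}

\begin{proof}
Put $\nu=(m-\mu_\Lambda)^+$. Summing over the cells of $\Delta'$, we
get
$$\delta(\Lambda)=\chi(\Lambda)-m\chi(\Delta')
+\sum_v\nu(v)-\sum_e\nu(e).$$
As $f$ is an immersion, $\nu(v)\le\nu(e)$ whenever $v$ is an end of
$e$. Hence
$\sum_v\nu(v)\le\frac12\sum_v\mathrm{val}(v)\nu(v)\le\sum_e\nu(e)$,
and both assertions follow.
\end{proof}

\begin{lem}\label{prune}
Suppose that $f$ is malnormal and that $\delta\ge0$ on all subgraphs
of $\Gamma$. Suppose also that some subgraph has $\delta=0$ and has
more than $m$ points over some vertex. Then there is a non-empty
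branched subgraph $\Lambda$ such that $\delta(\Lambda)=0$ and
$\mu_\Lambda>m$ on every cell of $f(\Lambda)$.
\end{lem}

\begin{proof}
Let $\Lambda$ be minimal among the subgraphs that have $\delta=0$ and
more than $m$ points over some vertex. An edge $e$ with
$\mu_\Lambda(f(e))\le m$ could be deleted, so there is none. There is
no isolated vertex $v$ either. Indeed, if $\mu_\Lambda(f(v))\le m$ it
could be deleted, and otherwise its deletion would give $\delta=-1$.

Suppose that $v$ has valence $1$, and let $e$ be its edge. Deleting
$v$ and $e$ lowers each of the two sums in $\delta$ by one. The edges
of $\Lambda$ over $f(e)$ number more than $m$, and their ends on the
side opposite to $v$ are distinct and different from $v$. So the
smaller graph still has more than $m$ points over a vertex, against
minimality.

Thus $\Lambda$ and $\Delta'=f(\Lambda)$ have all valences at least
$2$, and $\mu_\Lambda>m$ on $\Delta'$. In particular
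$\chi(\Lambda)=m\chi(\Delta')$. Suppose that a component $Z$ of
$\Lambda$ is a circle, and let $\Lambda'=\Lambda\setminus Z$.
Lemma~\ref{count} gives $\delta(\Lambda')\le0$, so equality holds in
that lemma. By minimality, $\mu_{\Lambda'}\le m$ everywhere. Hence
$\mu_{\Lambda'}$ is constant on the component $\Delta_0$ of $\Delta'$
containing $f(Z)$. If this constant is positive, the part of
$\Lambda'$ over $\Delta_0$ is a finite cover, and a power of the
closed path $f(Z)$ has a closed lift in $\Lambda'$. If it is zero,
then $\Delta_0$ is a circle, and $Z$ covers it with degree greater
than $m$. Both cases contradict the malnormality of $f$.
\end{proof}

\subsection{The module of an extension}

Let $R=\Q F$, and let $D=\Q((F))$ be the Malcev--Neumann division ring
of series with well-ordered support \cite{N}. Modules are left
$R$-modules. Unadorned tensor products are over $\Q$, and $F$ acts
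diagonally on a tensor product of modules. Put
$$\beta_i(N)=\dim_D\Tor^R_i(D,N).$$
The ring $R$ is a free ideal ring, so submodules of free modules are
free \cite{Co}. Hence $\Tor_2$ vanishes, and $\beta_1$ does not
increase on passing to a submodule.

For finitely generated $H$ and $K$ we have $\beta_1(\Q[F/H])=\rr(H)$.
Splitting $F/H\times F/K$ into orbits then gives
$$\beta_1(\Q[F/H]\otimes\Q[F/K])=\rr(H,K).$$

For $H\le K\le F$, let $M(H,K)$ be the kernel of $\Q[F/H]\to\Q[F/K]$.
The following properties are standard.

\begin{obs}\label{M}
Let $I_K$ be the augmentation ideal of $\Q K$.
\begin{itemize}
\item[(i)] $M(H,K)\cong RI_K/RI_H$, and $RI_K$ is free of rank
$\rk(K)$. The module $M(H,K)$ is induced from the corresponding module
over $\Q K$.
\item[(ii)] If $K=\gen{H,g_1,\dots,g_s}$, then $M(H,K)$ is generated
by the elements $g_iH-H$. Moreover
$K=\{g\in F\mid gH-H\in M(H,K)\}$.
\item[(iii)] Joins of extensions of $H$ correspond to sums of modules,
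and $M(K,K')\cong M(H,K')/M(H,K)$ if $K\le K'$.
\item[(iv)] A submodule of $\Q[F/H]$ that is spanned by differences of
points is of the form $M(H,K)$.
\end{itemize}
\end{obs}

\subsection{Chains with well-ordered support}

Tensoring the chain complex of $T$ with a module $N$ gives a free
resolution of $N$. It shows that $\Tor_1^R(D,N)$ and $D\otimes_RN$ are
the kernel and the cokernel of the $D$-linear map
$$\partial\colon\bigoplus_{a\in A}D\otimes N\longrightarrow D\otimes N,$$
which sends $s\otimes\xi$ in the summand $a$ to
$sa\otimes a\inv\xi-s\otimes\xi$.

An element of $D\otimes N$ is a series $\sum g\otimes\xi_g$ with
well-ordered support, whose coefficients span a finite-dimensional
space. We view it as the chain on $T$ with value $g\xi_g$ at the
vertex $g$, or at the edge $(g,a)$ for the summand $a$. Such chains
are called \emph{admissible}. The map $\partial$ is then the usual
boundary of infinite chains with values in the vector space $N$.

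Let $z$ be an admissible chain with values in $N\otimes N'$, and let
$\lambda$ be any linear form on $N'$. The \emph{contraction}
$(1\otimes\lambda)z$ is an admissible chain with values in $N$, and
contraction commutes with $\partial$. The next lemma is the
leading-term proof of \eqref{HN} from \cite{Mi,Di}, written for
modules.

\begin{lem}\label{submult}
If $\beta_1(N)$ and $\beta_1(N')$ are finite, then
$\beta_1(N\otimes N')\le\beta_1(N)\beta_1(N')$.
\end{lem}

\begin{proof}
Let $E_a(N)\le N$ be the space of values at $(1,a)$ of the admissible
cycles that vanish on all smaller edges. We claim that
$\beta_1(N)=\sum_a\dim E_a(N)$.

Linear projections $N\to E_a(N)$ induce a $D$-linear map from the
space of admissible cycles to $\bigoplus_aD\otimes E_a(N)$. This map
preserves the least term of each cycle, so it is injective.
Conversely, choose cycles whose least terms form bases of the
$E_a(N)$. In a non-trivial $D$-linear combination of them, the least
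terms cannot cancel. This proves the claim.

Contraction on either side gives
$E_a(N\otimes N')\le E_a(N)\otimes E_a(N')$, and the lemma follows.
\end{proof}

\section{Extremal intersections}\label{sec HN}

A pair $(H,K)$ of finitely generated non-cyclic subgroups of $F$ is
\emph{extremal} if $\rr(H,K)=\rr(H)\rr(K)$.

\begin{thm}\label{main}
If $(H,K)$ is extremal, then the malnormal closure of one of $H$ and
$K$ has rank two and contains a conjugate of the other.

A pair of finitely generated non-cyclic malnormal subgroups is
extremal if and only if one of them has rank two and contains a
conjugate of the other.
\end{thm}

The proof occupies this section. We write $m=\rr(H)$ and $n=\rr(K)$.

\subsection{Passing to the malnormal closure}

\begin{lem}\label{closure}
If $(H,K)$ is extremal and $\bar H$ is the malnormal closure of $H$,
then $(\bar H,K)$ is extremal.
\end{lem}

\begin{proof}
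By \cite[Section 4.4]{MVW}, $\bar H$ is reached from $H$ in finitely
many steps of the form $H\le H'=\gen{H,g}$, where $H\cap gHg\inv$
contains some $u\ne1$. It suffices to treat one step.

The module $M=M(H,H')$ is generated by $gH-H$, which is killed by
$u-1$. Since $u-1$ is invertible in $D$, we have $\beta_0(M)=0$. The
exact sequence
$$0\to M\to\Q[F/H]\to\Q[F/H']\to0$$
therefore gives $\beta_1(M)=m-\rr(H')$. Tensoring this sequence with
$\Q[F/K]$ and using Lemma~\ref{submult}, we obtain
$$mn=\rr(H,K)\le(m-\rr(H'))\,n+\rr(H',K).$$
So $\rr(H',K)\ge\rr(H')\,n$, and equality holds by \eqref{HN}.
\end{proof}

\subsection{Comparing the two graphs}

Put $X=F/H$ and $Y=F/K$. For $x\in X$ and an edge $e$ of $T$, the pair
$(x,e)$ is \emph{essential} if $e$ is the least edge of some
bi-infinite line in $T_x$. We recall the proof of the following fact
from \cite{Mi}.

\begin{lem}\label{essential}
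For each edge $e$ of $T$, at most $m$ pairs $(x,e)$ are essential.
\end{lem}

\begin{proof}
Delete from $\Gamma(H)$ the edges represented by essential pairs.
Suppose that a component of the remaining graph is a tree. It lifts to
a finite subtree $S$ of some $T_x$, and all the edges of $T_x$ leaving
$S$ are essential. Let $e'$ be the greatest of them. A line in $T_x$
with least edge $e'$ must leave $S$ through a second edge, which is
smaller than $e'$. This is absurd.

So the remaining graph has $\chi\le0$, and at most $m$ edges were
deleted. Since $F$ acts freely on the edges of $T$, distinct pairs
$(x,e)$ with the same $e$ represent distinct edges of $\Gamma(H)$.
\end{proof}

For the rest of this section, $\mu$ and $\delta$ refer to the
immersion $f\colon\Gamma(H,K)\to\Gamma(K)$ and to the integer
$m=\rr(H)$.

\begin{prop}\label{compare}
Let $\Lambda$ be a subgraph of $\Gamma(H,K)$.
\begin{itemize}
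\item[(i)] We have $\delta(\Lambda)\ge0$.
\item[(ii)] Suppose that $K$ is malnormal, that $\delta(\Lambda)=0$,
and that $\mu_\Lambda>m$ at every vertex of $\Gamma(K)$. Then
$\Gamma(K)$ has fewer vertices than $\Gamma(H)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $L$ be the field of rational functions over $\Q$ in variables
$t_x$ ($x\in X$), with the action $g\cdot t_x=t_{gx}$. Then $F$ acts
semilinearly on the vector space $L[X]$, and it preserves the subspace
$$V=\Big\{\sum_x\ell_x\,x\ \Big|\ \sum_x\ell_x\,t_x^{\,i}=0
\text{ for }0\le i<m\Big\}.$$
Vandermonde determinants show that $V\cap L[X']$ has dimension
$(|X'|-m)^+$ for every finite $X'\subseteq X$. In particular, a
non-zero vector of $V$ has more than $m$ non-zero coordinates.

Fix $y\in Y$, with stabilizer $K_y$. For a cell $c$ of $T_y$, let
$V(y,c)$ consist of the vectors of $V$ supported on those $x$ for
which $(x,y,c)$ represents a cell of $\Lambda$. Its dimension is
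$(\mu_\Lambda-m)^+$, evaluated at the cell of $\Gamma(K)$ represented
by $(y,c)$. For $j=0,1$, let $C_j(y)$ be the space of $j$-chains $z$
on $T_y$ with well-ordered support and with $z(c)\in V(y,c)$ for all
$c$.

Let $L((K_y))$ be the skew Malcev--Neumann division ring, in which
$k\ell=(k\cdot\ell)k$ \cite{N}. The group $K_y$ acts freely on the
$j$-cells of $T_y$, with finitely many orbits, represented by cells
$c_i$ say. The order on each orbit is the order of $K_y$. Hence
$$C_j(y)\cong\bigoplus_i L((K_y))\otimes_LV(y,c_i).$$
The boundary $\partial\colon C_1(y)\to C_0(y)$ is linear over
$L((K_y))$, and
$$\dim C_0(y)-\dim C_1(y)=\delta(\Lambda).$$

We next observe that \emph{a cycle $z$ which is a finite sum of
elements of spaces $C_1(y)$ must be zero}. Otherwise, let $e$ be the
least edge in its support. For each $x$, the $x$-coordinate $z_x$ is a
cycle supported in $T_x$. If $z_x(e)\ne0$, the support of $z_x$
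contains a line through $e$, so $(x,e)$ is essential. But $z(e)$ is a
non-zero vector of $V$, so this happens for more than $m$ points $x$,
contrary to Lemma~\ref{essential}.

In particular $\partial$ is injective on $C_1(y)$, which proves (i).

Under the hypotheses of (ii), $\partial\colon C_1(y)\to C_0(y)$ is
bijective for every $y$. Let $X_1$ and $Y_1$ be the sets of those
$x\in X$ and $y\in Y$ whose trees contain the vertex $1$. They are in
bijection with the vertex sets of $\Gamma(H)$ and $\Gamma(K)$. The
spaces $V(y,1)$, for $y\in Y_1$, are non-zero subspaces of
$V\cap L[X_1]$. We claim that their sum is direct.

Suppose that $\sum_{y\in Y_1}\xi_y=0$, with $\xi_y\in V(y,1)$. Let
$z^y\in C_1(y)$ be the chain whose boundary is $\xi_y$, placed at the
vertex $1$. Then $\sum_yz^y$ is a cycle, so it is zero. Consequently
$z^y$ is supported in the union of the trees $T_y\cap T_{y'}$, with
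$y'\in Y_1\setminus\{y\}$. This union is finite because $K$ is
malnormal. The values of the boundary of a finite chain add up to
zero, so $\xi_y=0$.

This proves the claim, and it gives $|Y_1|\le|X_1|-m$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $H$ is malnormal and $K\le H$, then $\rr(H,K)=n$. Such a pair is
therefore extremal exactly when $H$ has rank two. In view of
Lemma~\ref{closure}, it remains to show that in an extremal pair
$(H,K)$ of malnormal subgroups, one is conjugate into the other.
Suppose not, and take a counterexample with $m+n$ least. The immersion
$f$ is malnormal.

Let $W$ be the largest branched subgraph of $\Gamma(H,K)$, so that
$\chi(W)=-mn=m\chi(\Gamma(K))$. By Lemma~\ref{count} and
Proposition~\ref{compare}(i), we have $\delta(W)=0$, and $\mu_W\ge m$
on all of $\Gamma(K)$. If $\mu_W=m$ at every vertex, then $W$ covers
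$\Gamma(K)$ with degree $m$. Malnormality then forces $m=1$, so $K$ is
conjugate into $H$, which was excluded.

Lemma~\ref{prune} thus applies, and gives a branched subgraph
$\Lambda$. Since $\delta$ is non-negative and additive over the
components of $f(\Lambda)$, we may assume that $\Delta=f(\Lambda)$ is
connected. Then $m\chi(\Delta)=\chi(\Lambda)<0$, so $\Delta$ is
branched. Hence $\Delta=\Gamma(K')$ for a non-cyclic free factor $K'$
of $K$, and $K'$ is malnormal in $F$. As $\Lambda$ lies in
$f\inv(\Delta)=\Gamma(H,K')$, we have
$$\rr(H,K')\ge-\chi(\Lambda)=m\,\rr(K').$$
So $(H,K')$ is extremal.

The subgroup $H$ is not conjugate into $K'$. If $K'$ were conjugate
into $H$, some component of $f\inv(\Delta)$ would map isomorphically
onto $\Delta$, and all the others would be trees because $f$ is
malnormal. This is impossible, as $\Lambda$ is branched and
$\mu_\Lambda\ge2$ on $\Delta$. Thus $(H,K')$ is again a
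counterexample. By minimality $\rr(K')=n$, and so $\Delta=\Gamma(K)$.

Now Proposition~\ref{compare}(ii) shows that $\Gamma(K)$ has fewer
vertices than $\Gamma(H)$. Exchanging the roles of $H$ and $K$ gives
the opposite inequality, a contradiction.
\end{proof}

\begin{cor}
Let $H$ and $K$ be finitely generated, with
$\rr(H\cap K)=\rr(H)\rr(K)>0$. Then $\gen{H,K}$ has rank two, and one
of $H$ and $K$ lies in no proper malnormal subgroup of $\gen{H,K}$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} in $F=\gen{H,K}$. Say that the malnormal
closure $\bar H$ has rank two and contains $gKg\inv$. Then
$\bar H\cap g\inv\bar Hg$ contains $H\cap K\ne1$, so $g\in\bar H$.
Hence $K\le\bar H$ and $\bar H=F$.
\end{proof}

\begin{example}
The closure cannot be omitted from Theorem~\ref{main}. The subgroups
$\gen{a^2,b^2}$ and $\gen{a^3,b^3}$ of $F(a,b)$ form an extremal pair,
since they intersect in $\gen{a^6,b^6}$. Neither is conjugate into the
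other, and both have malnormal closure $F(a,b)$.
\end{example}

\section{Prime extensions}\label{sec prime}

From now on $r=\rk(F)\ge1$. We call an extension $H\le K$ \emph{tight}
if $H$ is compressed in $K$ and $\rk(H)=\rk(K)$. Let $\calL(H,K)$ be
the set of intermediate subgroups of that same rank. The extension is
\emph{prime} if $\calL(H,K)$ has exactly two elements.

Any inclusion between members of $\calL(H,K)$ is tight. Tight
extensions are algebraic, so $\calL(H,K)$ is finite \cite{MVW}. Every
inclusion between free groups of rank two is tight.

If $\phi$ is an endomorphism and $\phi(F)\le F$ is tight, then
decompositions $\phi=\phi_1\cdots\phi_s$ correspond to chains
$F\ge\phi_1(F)\ge\phi_1\phi_2(F)\ge\cdots$ in $\calL(\phi(F),F)$. The
chain determines the decomposition up to the insertion of products
$\alpha\alpha\inv$ of automorphisms.

We shall use the following results.

\begin{thm}[Jaikin-Zapirain {\cite[Corollaries 1.2 and 1.5]{J}}]
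\label{jaikin}
A finitely generated subgroup $H$ is compressed in $F$ if and only if
$\beta_1(M(H,F))=0$. If $H\le F$ is tight, then $\calL(H,F)$ is closed
under intersections and joins.
\end{thm}

In \cite{J}, dimensions are taken over the universal division ring of
fractions of $R$. That ring embeds in $D$ over $R$ \cite{Le}, so they
agree with ours.

\begin{thm}[Shenitzer \cite{Sh}, Swarup \cite{Sw}]\label{split}
If $F=G_1*_{\gen x}G_2$ with $x\ne1$, then $x$ is primitive in $G_1$
or in $G_2$. If $F$ is the HNN extension $\gen{G,t\mid txt\inv=y}$
with $x\ne1$, then $G=G_1*G_2$, where one of $x,y$ lies in $G_1$ and a
$G$-conjugate of the other generates $G_2$.
\end{thm}

\subsection{Torsion modules}

Following Cohn, we call a module \emph{torsion} if it is finitely
generated and $\beta_0=\beta_1=0$. Equivalently, it is presented by a
square matrix that is invertible over $D$.

Let $S\to N$ be a homomorphism, with $S$ torsion and $\beta_1(N)=0$.
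Its image is torsion, being a quotient of $S$ and a submodule of $N$.
In particular the image is finitely presented, so the kernel is
finitely generated. The kernel is then torsion too, by the long exact
sequence. Thus torsion modules form an abelian category. Because $R$
is a free ideal ring, each of them has finite length in this category
\cite[Section 3.2]{Co}. \emph{The terms simple and composition factor
always refer to this category.}

If $H\le F$ is tight, then $M(H,F)$ is torsion by
Theorem~\ref{jaikin}. By Fact~\ref{M}(i), an intermediate subgroup $K$
lies in $\calL(H,F)$ exactly when $M(H,K)$ is torsion.

For a finitely generated subgroup $K$ and a $\Q K$-module $N$, write
$\Ind_KN=R\otimes_{\Q K}N$. Since $D$ is a vector space over
$\Q((K))$, this module is torsion if and only if $N$ is torsion over
$\Q K$.

A module is \emph{wandering} if each finite-dimensional subspace $U$
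satisfies $U\cap gU=0$ for all but finitely many $g\in F$. Submodules
of wandering modules are wandering, and so is $N\otimes N'$ if $N'$
is.

If $H$ is malnormal in $K$, then $M(H,K)$ is wandering. Indeed, the
support of a non-zero vector contains two points of $F/H$ with the
same image in $F/K$. Such a pair has trivial stabilizer, so only
finitely many elements move it into a given finite set.

\begin{prop}\label{flow}
Let $\beta_1(N)=\beta_1(N')=0$, and let $S$ be torsion. Suppose either
that $N'$ is wandering, or that $S$ is simple and wandering. Then
every homomorphism $S\to N\otimes N'$ is zero.
\end{prop}

\begin{proof}
By Lemma~\ref{submult}, $\beta_1(N\otimes N')=0$. So the kernel and
the image are torsion, and in both cases the image is wandering. It
thus suffices to show that a wandering torsion submodule $S$ of
$N\otimes N'$ is zero.

Let $\xi\in S$, and choose finite-dimensional spaces $U,U'$ with
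$\xi\in U\otimes U'$. As $D\otimes_RS=0$, there is an admissible chain
$z$ with values in $S$ whose boundary is $\xi$, placed at the vertex
$1$. If a linear form on $N'$ vanishes on $U'$, the corresponding
contraction of $z$ is a cycle, and it is zero because $\beta_1(N)=0$.
Hence $z$ has its values in $N\otimes U'$, and by symmetry in
$U\otimes U'$.

Together with admissibility, this gives a finite-dimensional space
$U_0\le S$ such that $z(g,a)\in U_0\cap gU_0$ for every edge $(g,a)$.
Since $S$ is wandering, $z$ has finite support. The values of
$\partial z$ then add up to zero, so $\xi=0$.
\end{proof}

\begin{prop}\label{coideal}
Let $H\le F$ be tight. Every simple wandering torsion submodule $S$ of
$M(H,F)$ equals $M(H,K)$ for some $K\in\calL(H,F)$.
\end{prop}

\begin{proof}
Let $P=\Q[F/H]/S$ and $P_0=M(H,F)/S$, and write $\bar x$ for the image
in $P$ of $x\in F/H$. Consider the homomorphism
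$\Q[F/H]\to P\otimes P$ given by $x\mapsto\bar x\otimes\bar x$. The
image of $S$ is killed by the augmentation of either factor, so it
lies in $P_0\otimes P_0$. It is zero by Proposition~\ref{flow}. Hence
$\bar x\mapsto\bar x\otimes\bar x$ defines a linear map on $P$.

Choose a basis $(b_i)$ of $P$ among the vectors $\bar x$. If
$\bar x=\sum c_ib_i$, then
$$\sum_{i,j}c_ic_j\,b_i\otimes b_j=\sum_ic_i\,b_i\otimes b_i.$$
Since $\bar x\ne0$, it follows that $\bar x$ is one of the $b_i$. So
$S$ is spanned by differences of points, and Fact~\ref{M}(iv) applies.
\end{proof}

\begin{lem}\label{induced}
Let $K$ be compressed in $F$, and let $N$ be a torsion $\Q K$-module.
\begin{itemize}
\item[(i)] If $K$ is malnormal, every torsion submodule of $\Ind_KN$
is induced from a torsion submodule of $N$.
\item[(ii)] If $N$ is simple and $\Ind_KN$ is wandering, then
$\Ind_KN$ is simple.
\end{itemize}
\end{lem}

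\begin{proof}
The module $P=\Ind_KN$ is a direct sum of translates $N_x$ of $N$,
indexed by $x\in F/K$. Let $S\le P$ be torsion, and take it simple in
case (ii). The map $\sum\xi_x\mapsto\sum(\xi_x+S)\otimes x$ sends $S$
into $(P/S)\otimes M(K,F)$. It vanishes on $S$ by Theorem~\ref{jaikin}
and Proposition~\ref{flow}. So $S$ contains the components of its
elements, that is, $S=\Ind_K(S\cap N)$. Both statements follow.
\end{proof}

\subsection{Extensions attached to a cyclic subgroup}

Let $d\in F$ be a \emph{non-power}, that is, a generator of a maximal
cyclic subgroup. Then $\gen d$ is compressed and malnormal, and the
torsion modules over $\Q\gen d$ are the finite-dimensional ones.

For a module $N$, let $N[d]$ be the sum of its finite-dimensional
$d$-invariant subspaces. Let $V$ be a finite-dimensional
$\Q\gen d$-module and let $d'$ be a non-power. Looking at supports in
$F/\gen d$, we find
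\begin{equation}\label{periodic}
(\Ind_{\gen d}V)[d]=V,\qquad
(\Ind_{\gen d}V)[d']=0\ \text{ if $\gen{d'}$ is not conjugate to
$\gen d$.}
\end{equation}

Let $H\le F$ be tight, and let $\Omega_d$ be the set of points of
$F/H$ with a finite $\gen d$-orbit. This set is finite, because $T_x$
contains the axis of $d$ for each $x\in\Omega_d$. A \emph{congruence}
is a $d$-invariant equivalence relation $\theta$ on $\Omega_d$. Let
$V_\theta$ be the span of the differences of equivalent points, and
define $K_\theta$ by $M(H,K_\theta)=RV_\theta$. When $\theta$ is the
total relation we write $K_d$ for $K_\theta$. This subgroup depends
only on the conjugacy class of $\gen d$.

\begin{prop}\label{cyclic}
We have $K_\theta\in\calL(H,F)$ and
$M(H,K_\theta)\cong\Ind_{\gen d}V_\theta$. The map
$\theta\mapsto K_\theta$ is an isomorphism from the lattice of
congruences onto $\calL(H,K_d)$.

If $K_d=F\ne H$, then $F$ is the fundamental group of a graph of
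groups with two vertex groups, $H$ and $\gen d$, and with one edge,
with group $\gen{d^k}$, for each orbit of length $k$ in $\Omega_d$.
\end{prop}

\begin{proof}
The kernel of $\Ind_{\gen d}V_\theta\to M(H,F)$ is torsion and meets
$V_\theta$ trivially. It is zero by Lemma~\ref{induced}(i). This
proves the first assertion, and \eqref{periodic} shows that $K_\theta$
determines $V_\theta$, hence $\theta$.

If $K\in\calL(H,K_d)$, the same lemma shows that $M(H,K)$ is generated
by its intersection with $\Q[\Omega_d]$. That intersection is
$V_\theta$, where $\theta$ relates the points with the same image in
$F/K$. So $K=K_\theta$.

Finally, consider the bipartite graph with vertex set
$F/H\sqcup F/\gen d$ and edge set $F\times_{\gen d}\Omega_d$, where
$[g,x]$ joins $gx$ to $g\gen d$. Its cycle space is the kernel
considered above, for the total congruence. If $K_d=F\ne H$, the graph
is also connected. It is then a tree, and Bass--Serre theory gives the
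last assertion.
\end{proof}

\subsection{Primality and irreducibility}

We write $\Phi_p(x)=1+x+\dots+x^{p-1}$, where $p$ always denotes a
prime number.

\begin{thm}\label{fried}
A proper tight extension $H<F$ is prime if and only if $M(H,F)$ is
simple. A prime extension has exactly one of the following types.
\begin{itemize}
\item[(a)] \emph{Malnormal type:} $H$ is malnormal in $F$.
\item[(b)] \emph{Power type:} $F=F_0*\gen d$ and $H=F_0*\gen{d^p}$.
Here $M(H,F)$ is induced from the $\gen d$-module $\Q[d]/(\Phi_p(d))$.
\item[(c)] \emph{Conjugation type:} $F=F_0*\gen t$ and
$H=F_0*\gen{tdt\inv}$, with $d\in F_0$ a non-power. Here $M(H,F)$ is
induced from the trivial $\gen d$-module $\Q$.
\end{itemize}
\end{thm}

\begin{proof}
If $M(H,F)$ is simple, the extension is clearly prime. Conversely,
suppose that it is prime. If $H$ is malnormal, then $M(H,F)$ is
wandering. By Proposition~\ref{coideal}, a simple submodule has the
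form $M(H,K)$ with $H\ne K\in\calL(H,F)$. So $K=F$, and $M(H,F)$ is
simple.

If $H$ is not malnormal, some $\Omega_d$ contains the point $H$ and a
second point. Then $K_d=F$, and $\Omega_d$ has only two congruences by
Proposition~\ref{cyclic}. Hence $\Omega_d$ is either a single orbit of
prime length $p$ or a pair of fixed points. In both cases the vectors
of sum zero in $\Q[\Omega_d]$ form a simple $\Q\gen d$-module, namely
the one in the statement. So $M(H,F)$ is simple by
Lemma~\ref{induced}(i).

In these two cases, Proposition~\ref{cyclic} gives respectively
$F=H*_{\gen{d^p}}\gen d$, and an HNN extension of $H$ over $\gen d$.
Theorem~\ref{split} then yields (b) and (c), after replacing $d$ by a
conjugate if necessary. The three types are distinguished by their
modules, in view of \eqref{periodic}.
\end{proof}

An endomorphism of $F$ is \emph{prime} if it is not invertible and is
not a product of two non-invertible endomorphisms. A matrix in
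$M_r(R)$ is \emph{irreducible} if it has the same property in
$M_r(R)$. Write $A=\{a_1,\dots,a_r\}$. The \emph{Fox Jacobian}
$J_\phi$ is defined by $\phi(a_i)-1=\sum_j(J_\phi)_{ij}(a_j-1)$, and
it satisfies the chain rule $J_{\alpha\beta}=\alpha(J_\beta)J_\alpha$.

\begin{cor}\label{jacobian}
An endomorphism $\phi$ of $F$ is prime if and only if $J_\phi$ is
irreducible in $M_r(\Q F)$.
\end{cor}

\begin{proof}
Let $H=\phi(F)$, so that $M(H,F)=R^r/R^rJ_\phi$. Suppose first that
$H\le F$ is tight. The preimage in $R^r$ of a torsion submodule is
free of rank $r$. So the torsion submodules are the modules
$R^rQ/R^rJ_\phi$, where $J_\phi=PQ$ in $M_r(R)$. Such a submodule is
zero exactly when $P$ is invertible, and is everything exactly when
$Q$ is invertible. Now apply Theorem~\ref{fried}.

Otherwise $H$ lies in a subgroup of rank less than $r$. Then
$\phi=\alpha\beta$ with $\beta(F)\le\gen{a_1,\dots,a_{r-1}}$ and
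$\alpha(a_r)=1$, so $\phi$ is not prime. The chain rule writes
$J_\phi$ as a matrix with a zero column times a matrix with a zero
row, so $J_\phi$ is not irreducible.
\end{proof}

\section{Decompositions into prime extensions}\label{sec ritt}

Throughout this section $H\le F$ is tight. An \emph{atom} is a minimal
member of $\calL(H,F)\setminus\{H\}$.

\subsection{Ritt moves}

\begin{lem}\label{atom}
Let $K$ be an atom. If $H<K$ has malnormal type, then $M(H,K)$ is
simple and wandering.

Otherwise there are a non-power $d\in F$ and an integer $j\ge1$ such
that $H\in\Omega_d$, $K\le K_d$ and $M(H,K)\cong\Ind_{\gen d}V$. Here
$V=\Q[d]/(\Phi_p(d^j))$ for the power type, and $V=\Q[d]/(d^j-1)$ for
the conjugation type. If $d\in K$, then $j=1$ and $M(H,K)$ is simple.
\end{lem}

\begin{proof}
Apply Theorem~\ref{fried} inside $K$ and induce to $F$. For the
malnormal type, use Lemma~\ref{induced}(ii). For the other types,
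write the non-power of $K$ given by that theorem as $d^j$, with $d$ a
non-power of $F$, and use Lemma~\ref{induced}(i).
\end{proof}

Two distinct atoms of malnormal type have non-isomorphic modules.
Indeed, the graphs of the scalar multiples of an isomorphism would be
infinitely many simple wandering submodules of $M(H,F)$. By
Proposition~\ref{coideal}, this would contradict the finiteness of
$\calL(H,F)$.

We call $H\le F$ a \emph{square} if $M(H,F)=M(H,K)\oplus M(H,K')$,
with two non-isomorphic simple summands. In that case
$\calL(H,F)=\{H,K,K',F\}$. Moreover $F=K*_HK'$, because the graph with
vertices $F/K\sqcup F/K'$ and edges $F/H$ is connected and has cycle
space $M(H,K)\cap M(H,K')=0$.

\begin{lem}\label{two atoms}
If $F$ is the join of two distinct atoms $K$ and $K'$, then either
$H\le F$ is a square, or $F=K_d$ for some non-power $d$.
\end{lem}

\begin{proof}
Assume that $F\ne K_d$ for all $d$. Put $M=M(H,K)$ and $M'=M(H,K')$,
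so that $M(H,F)=M+M'$. If both atoms have malnormal type, then $M$ and
$M'$ are simple and non-isomorphic, and we are done.

Suppose that $K$ has another type, and take $d$ as in
Lemma~\ref{atom}. Either $M'$ is wandering, or $K'\le K_{d'}$ with
$\gen{d'}$ not conjugate to $\gen d$. In both cases $M'[d]=0$. Every
non-zero torsion submodule of $M$ meets $M[d]$ non-trivially, by
Lemma~\ref{induced}(i). Hence $M\cap M'=0$ and $M\not\cong M'$.

Now $dH-H$ lies in $M(H,F)[d]=M[d]$. So $d\in K$, and $M$ is simple.
The module $M'$ is simple too, by Lemma~\ref{atom} or by the same
argument.
\end{proof}

We call $H\le F$ a \emph{Ritt extension} if it is
\begin{itemize}
\item[(R1)] a square,
\end{itemize}
or if $F=K_d$ for some $d$ such that $\Omega_d$ consists of
\begin{itemize}
\item[(R2)] one orbit of length $pq$, with $p\ne q$ prime;
\item[(R3)] three fixed points; or
\item[(R4)] two orbits of the same prime length $p$.
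\end{itemize}
Suppose that two members $C<J$ of a maximal chain of $\calL(H,F)$ form
a Ritt extension, with $J$ as the ambient group. A \emph{Ritt move}
replaces the part of the chain between $C$ and $J$ by another maximal
chain of $\calL(C,J)$.

\begin{example}\label{models}
Examples of (R2), (R3) and (R4) are
\begin{gather*}
\gen{a^{pq},b}\le F(a,b),\qquad
\gen{a,bab\inv,cac\inv}\le F(a,b,c),\\
\gen{a^p,ba^pb\inv}\le F(a,b).
\end{gather*}
By Proposition~\ref{cyclic}, the lattices of these three kinds have
$4$, $5$ and $p+5$ elements. In (R4) there are $p$ maximal chains of
length two, one for each identification of the two orbits. There are
also two of length three, which collapse the orbits one after the
other. The last example, with its lattice, is due to Thom \cite{Th}.
\end{example}

\begin{thm}\label{ritt}
Let $H\le F$ be tight, and consider two maximal chains of
$\calL(H,F)$.
\begin{itemize}
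\item[(i)] They are related by a finite sequence of Ritt moves.
\item[(ii)] They have the same number of steps of conjugation type,
and the same number of steps of malnormal type. The modules of the
latter steps agree up to order and isomorphism.
\end{itemize}
\end{thm}

\begin{proof}
(i) We use induction on $|\calL(H,F)|$. The maximal chains through a
given atom are then all related. Call two atoms \emph{linked} if the
chains through them are related. This is an equivalence relation. Two
atoms whose join is not $F$ are linked, by induction. By
Lemma~\ref{two atoms}, it remains to treat atoms $K_\theta$ and
$K_{\theta'}$, where $F=K_d$ and $\theta,\theta'$ are distinct minimal
congruences with total join.

A minimal congruence either folds one orbit, dividing its length by a
prime, or identifies two orbits of equal length. So $\Omega_d$ has at
most three orbits. If it has three, both congruences are
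identifications and the orbits are fixed points, which is (R3). If it
has one, both are folds, which gives (R2).

If it has two orbits, one of the congruences is an identification, so
the orbits have the same length $k$, and $k>1$ since
$\theta\ne\theta'$. For $k$ prime this is (R4). For $k$ composite, let
$\theta''$ be a fold of the first orbit. Its joins with $\theta$ and
with $\theta'$ are not total. So both atoms are linked to
$K_{\theta''}$, and hence to each other.

(ii) A maximal chain gives a filtration of $M(H,F)$ whose quotients
are described by Lemma~\ref{atom}. By Lemma~\ref{induced}(i), the
composition factors of $\Ind_{\gen d}V$ are induced from those of $V$,
and they are not wandering. So the modules of the malnormal steps are
exactly the wandering composition factors of $M(H,F)$.

A step of conjugation type contributes exactly one composition factor
induced from a trivial module of a maximal cyclic subgroup. By
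\eqref{periodic}, the other steps contribute none. The
Jordan--H\"older theorem concludes the proof.
\end{proof}

By Example~\ref{models}, the number of steps of power type can vary.

\begin{cor}\label{height}
If the longest chains of $\calL(H,F)$ have length two, then
$|\calL(H,F)|\le5$. If moreover $r=2$, then $|\calL(H,F)|\le4$.
\end{cor}

\begin{proof}
If there are two maximal chains, some Ritt move applies, and it must
involve the whole lattice. So $H\le F$ is of kind (R1), (R2) or (R3).
In case (R3), the graph of groups of Proposition~\ref{cyclic} has two
vertices and three edges. Then $F$ maps onto a free group of rank two
with non-trivial kernel, and so $r\ge3$.
\end{proof}

The rank two extensions of a finitely generated non-cyclic subgroup of
$F(a,b)$ form the lattice $\calL(H,F)$, where $H$ is the least of
them. So Corollary~\ref{height} answers the question of Thom quoted in
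the introduction.

\subsection{Chains of malnormal extensions}

\begin{prop}\label{width}
There are at most $r-1$ atoms of malnormal type.
\end{prop}

\begin{proof}
There are none if $r=1$, so let $r\ge2$, and let $K_1,\dots,K_s$ be
these atoms. Consider the malnormal immersion
$f\colon\Gamma(H)\to\Gamma(K_i)$, with $m=1$. Then
$\delta(\Lambda)=\chi(\Lambda)-\chi(f(\Lambda))$.

Identifying the cells of $\Lambda$ that have the same image turns
$\Gamma(H)$ into a connected graph of rank $r+\delta(\Lambda)$,
through which $f$ factors. Since $H$ is compressed,
$\delta(\Lambda)\ge0$. By Lemma~\ref{count}, $\delta(\Gamma(H))=0$ and
$f$ is onto. As $H\ne K_i$, some vertex has two preimages. So
Lemma~\ref{prune} gives a non-empty branched subgraph $\Lambda_i$ of
$\Gamma(H)$ in which every edge has the same image in $\Gamma(K_i)$ as
another edge.

Form the graph with vertex set $F/H\sqcup\bigsqcup_iF/K_i$ and with an
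edge $(x,i)$ from each $x\in F/H$ to its image in $F/K_i$. The modules
$M(H,K_i)$ are simple and pairwise non-isomorphic, so their sum is
direct. This says that the graph is a forest.

Let $I\subseteq\{1,\dots,s\}$ be non-empty. For a fixed edge $e$ of
$T$, consider the edges $(x,i)$ such that $i\in I$ and $(x,e)$
represents an edge of $\Lambda_i$. They span a finite forest, which is
non-empty for a suitable $e$. Its vertices in the sets $F/K_i$ have
valence at least $2$, so it has a leaf in $F/H$. Hence some edge of
$\Gamma(H)$ lies in $\Lambda_i$ for exactly one $i\in I$.

We may therefore renumber so that the unions
$\Lambda_1\cup\dots\cup\Lambda_j$ increase strictly with $j$. They are
branched subgraphs of $\Gamma(H)$, so $s\le-\chi(\Gamma(H))=r-1$.
\end{proof}

\begin{thm}\label{distributive}
Suppose that some maximal chain of $\calL(H,F)$ has only steps of
malnormal type. Then all members of $\calL(H,F)$ are malnormal in $F$,
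and $K\mapsto M(H,K)$ is an isomorphism onto the lattice of all
torsion submodules of $M(H,F)$.

Moreover, $\calL(H,F)$ is the distributive lattice of lower sets of a
finite poset whose antichains have at most $r-1$ elements. In
particular, it is a chain if $r=2$.
\end{thm}

\begin{proof}
By Lemma~\ref{atom}, all composition factors of $M(H,F)$ are
wandering. So every step of every maximal chain has malnormal type,
and the first claim follows by transitivity of malnormality.

Let $S\le M(H,F)$ be torsion, and let $K\in\calL(H,F)$ be maximal with
$M(H,K)\le S$. If $S/M(H,K)$ were non-zero, it would contain a simple
wandering submodule of $M(K,F)$. Proposition~\ref{coideal} would then
contradict the choice of $K$. Thus $S=M(H,K)$.

In particular $\calL(H,F)$ is modular. If it were not distributive,
$M(H,F)$ would have a torsion subquotient $N\oplus N$ with $N\ne0$,
and hence infinitely many torsion submodules. So it is distributive,
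and by Birkhoff's theorem it is the lattice of lower sets of a finite
poset. An antichain of size $s$ gives a member of $\calL(H,F)$ with
$s$ covers, and Proposition~\ref{width} gives $s\le r-1$.
\end{proof}

When $H=\phi(F)$ satisfies this hypothesis, the theorem is a converse
to the chain rule. In every factorization $J_\phi=PQ$ in $M_r(R)$, we
have $Q=UJ_\alpha$, where $U$ is invertible and $\phi=\alpha\beta$ for
some endomorphisms $\alpha,\beta$.

\subsection{Rank two}

Let $F=F(a,b)$, and write $(u,v)$ for the endomorphism sending $a$ to
$u$ and $b$ to $v$. Products are compositions, with the right factor
applied first. Put
$$\pi_p=(a^p,b),\qquad\pi'_p=(a,b^p),\qquad\kappa=(a,bab\inv).$$

\begin{thm}\label{rank two}
The monoid of injective endomorphisms of $F(a,b)$ is generated by the
automorphisms and the primes. A set of defining relations consists of
those giving the product of an automorphism with a generator, on
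either side, together with
\begin{align}
\pi_p\cdot(a,u)&=(a,\pi_p(u))\cdot\pi_p,\label{r1}\\
\kappa\cdot(a,ubu\inv)&=(a,\kappa(u)b)\cdot\kappa,\label{r2}\\
\pi_p\cdot\pi_q&=\pi_q\cdot\pi_p,\label{r3}\\
\pi_p\cdot\kappa&=\kappa\cdot\pi_p\cdot\pi'_p.\label{r4}
\end{align}
Here $p$ and $q$ are prime numbers, and $u\in F$ is any word for which
all the displayed factors are prime.
\end{thm}

\begin{proof}
The identities are checked on $a$ and $b$, and generation follows from
the finiteness of the lattices. By Theorem~\ref{ritt}, it suffices to
consider a Ritt extension $H\le F$. We must connect its maximal chains
by pairs of chains that, in a suitable basis of $F$, come from the two
sides of an identity. The kind (R3) does not occur, as we saw in
Corollary~\ref{height}.

\emph{Kind} (R1). Here $F=K*_HK'$. By Proposition~\ref{width}, we may
assume that $H<K'$ is not of malnormal type.

Suppose that $K'=\gen{x,y}$ and $H=\gen{x^p,y}$. Then
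$F=K*_{\gen{x^p}}\gen x$. By Theorem~\ref{split}, $K$ has a basis
$(x^p,z)$, and then $(x,z)$ is a basis of $F$. Writing $y=u(x^p,z)$,
we obtain \eqref{r1}.

Suppose instead that $K'=\gen{x,t}$ and $H=\gen{x,y}$, with
$y=txt\inv$. Then $F=\gen{K,t\mid txt\inv=y}$. Since $M(H,K')$ is
simple, $x$ is a non-power of $F$ by Lemma~\ref{atom}.
Theorem~\ref{split} now shows that $K$ has a basis $(x,y')$ with
$y=wy'w\inv$ for some $w\in K$. Put $z=w\inv t$. Then $y'=zxz\inv$,
and $(x,z)$ is a basis of $F$. In this basis $K=\kappa(F)$, so
$w=\kappa(u)$ for some $u$, and $K'=\gen{x,wz}$. This is \eqref{r2}.

\emph{Kind} (R2). After conjugating $d$, we have
$F=H*_{\gen{d^{pq}}}\gen d$. So $F$ has a basis $(d,z)$ with
$H=\gen{d^{pq},z}$, which gives \eqref{r3}.

\emph{Kind} (R4). Conjugate $d$ so that $H\in\Omega_d$, and let
$t\inv H$ be any point of the other orbit. By
Proposition~\ref{cyclic},
$$F=\gen{H,d,t\mid d^p=x,\ td^pt\inv=y}$$
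for some $x,y\in H$. The atom identifying $H$ with $t\inv H$ is the
HNN extension $K=\gen{H,t\mid txt\inv=y}$, and
$F=K*_{\gen{d^p}}\gen d$. In particular $x$ is a non-power of $K$.

As above, after multiplying $t$ on the left by an element of $H$, the
pair $(x,t)$ is a basis of $K$ and $H=\gen{x,txt\inv}$. Then $(d,t)$
is a basis of $F$. In this basis, \eqref{r4} relates the chain
$H<K<F$ to a chain of length three. This applies to all $p$ chains of
length two. The two chains of length three are related by \eqref{r1}
with $u=b^p$.
\end{proof}

\section{Some open questions}\label{sec open}

\begin{itemize}
\item[(1)] Theorem~\ref{main} reduces the description of all extremal
pairs to the case where $F$ has rank two and is the malnormal closure
of $H$. Can these pairs be produced by a finite list of constructions?

\item[(2)] For malnormal subgroups of rank at least three, we have
shown that \eqref{HN} is strict. What is the best bound for
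$\rr(H,K)$ in that class? Is it linear in $\rr(H)+\rr(K)$?

\item[(3)] A presentation like that of Theorem~\ref{rank two} in
higher rank would require normal forms for squares. In particular one
needs them when both atoms have malnormal type. What are these forms?

\item[(4)] The strengthened Hanna Neumann inequality holds in surface
groups \cite{AJ}. Our arguments use the fact that a tree has no
$2$-cells. Do Theorems~\ref{main} and~\ref{ritt} have analogues for
surface groups?
\end{itemize}

\end{document}
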